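\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]

\def\eps{\epsilon}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\BB{{\mathcal B}}
\def\GG{{\mathcal G}}
\def\LL{{\mathcal L}}
\def\MM{{\mathcal M}}
\def\QQ{{\mathcal Q}}
\def\WW{{\mathcal W}}
\def\ASf{{\mathsf A}}
\def\bSf{{\mathsf b}}
\def\TSf{{\mathsf T}}
\def\hh{{\mathfrak h}}
\def\mm{{\mathbf m}}
\def\dd{{\mathrm d}}
\def\one{{\mathbf 1}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Fluctuations in steady states of hard spheres]{Long-Range Correlations and Large Deviations\\ in Steady States of a Hard Sphere Gas\\ with Small Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider hard spheres that fall in a uniform field and are exchanged with particle reservoirs. The mass of the gas is small, but its distribution need not be close to a Maxwellian. We determine the Boltzmann--Grad limit of the fluctuations in the exact steady state of this system. They are Gaussian, with the covariance predicted by fluctuating kinetic theory, and the gas is correlated over macroscopic distances. Near their mean, the large deviations of the currents are given by a time-independent solution of a Hamiltonian system. The proofs use dispersion to make a cluster expansion converge on the whole time axis.
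\end{abstract}

\maketitle

\section{Introduction}\label{S-Intro}

Consider a gas of hard spheres of diameter $\eps$, with positions and velocities $z_i=(x_i,v_i)\in\R^3\times\R^3$. In the Boltzmann--Grad scaling the number of spheres is of order $\eps^{-2}$. The Boltzmann equation then describes the typical value of the observables
$$
X(\varphi):=\sum_i\varphi(z_i)\simeq\eps^{-2}\int F\varphi\,\dd z\,.
$$
It gives no information on their fluctuations, which are of order $\eps^{-1}$. At equilibrium these fluctuations are asymptotically a white noise, so that disjoint regions of space are independent.

A gas kept in a steady state by reservoirs is expected to behave differently, because of two mechanisms. The first is the creation of correlations by collisions. Set
$$
\bSf:=((v_*-v)\cdot\omega)_+\,,\quad v':=v+((v_*-v)\cdot\omega)\omega\,,\quad v'_*:=v_*-((v_*-v)\cdot\omega)\omega\,,
$$
and let $F,F_*,F',F'_*$ be the values of $F(x,\cdot)$ at $v,v_*,v',v'_*$. Collisions at $x$ produce correlated pairs at the net rate
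\begin{equation}\label{DefR}
R(x,v,v_*):=\int_{\mathbb S^2}(F'F'_*-FF_*)\,\bSf\,\dd\omega\,,
\end{equation}
which vanishes identically only for local Maxwellians. The second mechanism is transport, which carries the two members of such a pair a macroscopic distance apart.

The resulting covariance was predicted by Ernst and Cohen \cite{EC} and by Spohn \cite{Spohn81,SpohnBook}. Long-range correlations are now regarded as a generic feature of nonequilibrium steady states \cite{DKS}. A second prediction concerns the amount of mass or energy exchanged with a reservoir over a long time. According to the additivity principle of Bodineau and Derrida \cite{BD}, its large deviations are produced by time-independent profiles. Statements of both kinds have been proved for stochastic lattice gases; see \cite{Spohn83} and the reviews \cite{MFT,Derrida}. For a gas whose collisions obey the laws of mechanics, the following question has remained open, to our knowledge.

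\smallskip
\noindent
\textbf{Problem.} \textit{Let a gas of hard spheres reach its nonequilibrium steady state, and only then let $\eps\to0$. Are the fluctuations Gaussian with the predicted covariance? Do correlations survive at macroscopic distances? Are the large deviations of the currents governed by a time-independent problem?}

\smallskip
We answer the three questions in the affirmative for a gas of small mass in a uniform field, the third one in a neighborhood of the mean current.

The difficulty is that the known expansions for fluctuations out of equilibrium hold on bounded time intervals, whereas a steady state has an infinite past. We overcome it with the idea used by Bardos, Gamba, Golse and Levermore \cite{BGGL} to construct eternal solutions of the Boltzmann equation. One works with weights made of collision invariants, and integrates the collision frequency along entire trajectories before taking any supremum. Dispersion makes this integral finite. Small mass then replaces short time, in both directions of time.

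\section{Main results}\label{S-Main}

\subsection{The particle system and its reservoirs}

Fix $G\in\R^3$ with $0<|G|\le1$, and let $0<\eps\le1$. Between collisions a sphere follows the flow
$$
\phi_s(x,v):=(x+sv+\tfrac12s^2G,\,v+sG)\,,\quad\hbox{ with generator }\ASf:=v\cdot\nabla_x+G\cdot\nabla_v\,.
$$
Collisions are elastic. The field disappears in a freely falling frame, so the following result of Alexander \cite{Alex} applies.

\smallskip
\noindent
\textbf{Theorem A.} \textit{Outside a Lebesgue null set of initial data, the motion of $N$ hard spheres in $\R^3$ is defined for all times. Its collisions are binary, nongrazing, and finite in number on bounded time intervals. The flow preserves Lebesgue measure.}

\smallskip
The reservoirs are described by two continuous functions $S(z)$ and $\kappa(z)$. Spheres are injected according to a Poisson process of intensity $\eps^{-2}S(z)\,\dd t\,\dd z$. An injection that would create an overlap is rejected. A sphere in the state $z$ is absorbed at rate $\kappa(z)$. With $\<v\>:=(1+|v|^2)^{1/2}$, we assume that
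\begin{equation}\label{Hyp}
0\le S\le\rho\,\one_{|x|\le1}e^{-|v|^2/2}\,,\qquad\<v\>\one_{|x|\ge1}\le\kappa\le\kappa_1\<v\>\,.
\end{equation}
Thus the unit ball is surrounded by an absorbing medium. It may contain any number of reservoirs, with unrelated densities, mean velocities and temperatures. In the rest of the ball $S$ and $\kappa$ may vanish, and there the motion is purely mechanical. The parameter $\rho$ controls the mass of the gas, and is an inverse Knudsen number.

We realize this process by means of \textit{inputs} $(t,z,\zeta)\in\R\times\R^6\times\R_+$, which form a Poisson process of intensity $\eps^{-2}\lambda$, where
$$
\dd\lambda:=S(z)e^{-\zeta}\,\dd t\,\dd z\,\dd\zeta\,.
$$
An accepted sphere is absorbed when the integral of $\kappa$ along its path reaches $\zeta$. The life interval of input $i$ is denoted by $I_i=[t_i^-,t_i^+]$, and its states at birth and death by $z_i^\pm$. For a rejected input $I_i=\{t_i^-\}$. The motion of almost every finite set of inputs is well defined (see the appendix).

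Set $\delta:=1/100$. A continuous complex-valued function of $z$ is called \textit{admissible} if its modulus is at most $\delta\<v\>^2$. Constants $C$ depend only on $G$ and $\kappa_1$. \textit{In all the statements below we assume \eqref{Hyp} with $\rho\le\rho_0$, where $\rho_0>0$ depends only on $G$ and $\kappa_1$.}

\subsection{Dispersion along entire trajectories}

For a free orbit $\phi_sz=(x(s),v(s))$, set
$$
K(s,z):=\left|\int_0^s\kappa(\phi_rz)\,\dd r\right|.
$$
The first lemma plays the role of Lemma 2.2 in \cite{BGGL}, whose antecedents are in \cite{IS,Hamda}.

\begin{Lem}\label{L-Nu}
One has $|x(s)-x(0)|\le2+K(s,z)$, and
$$
\nu:=\sup_z\int_\R\<v(s)\>e^{-K(s,z)/2}\,\dd s\le16+4|G|^{-1/2}\,.
$$
\end{Lem}

Collisions can delay the escape of any one sphere. The next lemma shows that they cannot delay a group of spheres on average, however often its members collide with each other.

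\begin{Lem}\label{L-Vir}
Consider $n$ paths defined on compact intervals $I_i$. Assume that they follow $\phi_s$, except for finitely many hard sphere collisions among themselves. Set
$$
E:=\sum_i|v_i^-|^2\,,\quad K:=\sum_i\int_{I_i}\kappa(z_i(t))\,\dd t\,,\quad L:=\sum_i\int_{I_i}\<v_i(t)\>\,\dd t\,,
$$
and $\Sigma:=n+E+K$. Then, for each $t$,
\begin{equation}\label{Energy}
\sum_{i:\,t_i^-\le t}|v_i(\min(t,t_i^+))|^2\le E+4n+2K\,,
\end{equation}
and
\begin{equation}\label{Length}
L\le28\,\Sigma/|G|\,.
\end{equation}
\end{Lem}

The proof uses the balance of $v$, of $|v|^2$ and of a truncation of $x\cdot v$. These are among the quantities from which the global Maxwellians of \cite{BGGL} are built. That collisions of hard spheres increase the virial is classical \cite{IP,Illner}.

\subsection{The kinetic equations}

Define
$$
\QQ(g;f):=\iint g_*\,(f'f'_*-ff_*)\,\bSf\,\dd\omega\,\dd v_*\,,
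$$
so that $\BB(f,f):=\QQ(1;f)$ is the Boltzmann collision integral. The limit will be described by the system
\begin{equation}\label{Ham}
\begin{aligned}
(\partial_t+\ASf+\kappa)\psi&=Se^\alpha+\QQ(\eta;\psi)\,,\\
(-\partial_t-\ASf+\kappa)\eta&=\kappa e^\beta+\QQ(\psi;\eta)\,.
\end{aligned}
\end{equation}
Apart from the field and the reservoirs, these are Hamilton's equations for the large deviation functional of Rezakhanlou \cite{Reza} and Bouchet \cite{Bouchet}, written in the variables of \cite{BGSS}. We understand them in the mild sense. With
$$
\GG_\pm f(t,z):=\int_0^\infty e^{-K(\pm s,z)}f(t\pm s,\phi_{\pm s}z)\,\dd s\,,
$$
the \textit{stationary problem} is to find time-independent functions such that
\begin{equation}\label{Stat}
\psi=\GG_-\big(Se^\alpha+\QQ(\eta;\psi)\big)\,,\qquad\eta=\GG_+\big(\kappa e^\beta+\QQ(\psi;\eta)\big)\,.
\end{equation}
The \textit{terminal problem} is posed for $t\le0$, with $\alpha=\beta=0$ and $\eta(0)=e^\varphi$:
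\begin{equation}\label{Term}
\psi=\GG_-\big(S+\QQ(\eta;\psi)\big)\,,\qquad\eta=e^{-K(|t|,z)+\varphi(\phi_{|t|}z)}+\GG_+\big(\kappa+\QQ(\psi;\eta)\big)\,.
\end{equation}
In \eqref{Term} the integral defining $\GG_+$ stops at $s=|t|$. We use the weights
$$
\MM(z):=e^{-(|v|^2+|x|)/8}\,,\qquad\WW(z):=e^{|v|^2/32}\,.
$$

\begin{Thm}\label{T-Kin}
There is a constant $C_1$ such that, for all admissible $\alpha,\beta,\varphi$, each of the problems \eqref{Stat} and \eqref{Term} has a unique solution with $|\psi|\le C_1\rho\MM$ and $|\eta|\le C_1\WW$. If $\alpha=\beta=\varphi=0$, both solutions are equal to $(F,1)$, where $F$ is a mild solution of
$$
(\ASf+\kappa)F=S+\BB(F,F)\,.
$$
\end{Thm}

From now on $F$ denotes this solution, and $R$ is given by \eqref{DefR}. One equation in \eqref{Ham} runs forward in time and the other backward. This causes no difficulty, because the contraction argument of \cite{BGGL} ignores the direction of time.

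\subsection{Fluctuations in the steady state}

\begin{Thm}\label{T-Gen}
(a) Start the gas from the empty state at time $-T_0$. Almost surely, its motion on any given bounded time interval is independent of $T_0$ for $T_0$ large enough. The process so defined is stationary. Its law at a fixed time is the only absolutely continuous invariant probability on finite configurations.

\smallskip
\noindent
(b) Let $\E$ denote expectation in this steady state. For admissible $\varphi$,
$$
\lim_{\eps\to0}\eps^2\log\E\,e^{X(\varphi)}=\int_0^1\!\!\int\varphi\,e^{\theta\varphi}\,\psi_\theta(0,z)\,\dd z\,\dd\theta\,,
$$
where $(\psi_\theta,\eta_\theta)$ solves \eqref{Term} with $\theta\varphi$ in place of $\varphi$. Moreover, each cumulant of $X(\varphi)$, multiplied by $\eps^2$, converges as $\eps\to0$.
\end{Thm}

For complex $\varphi$, the logarithm is defined by continuity along $\theta\varphi$. At first order in $\varphi$, statement (b) gives $\eps^2\E X(\varphi)\to\int F\varphi\,\dd z$, so that $F\ge0$ a.e. Our subject is the higher orders.

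For real continuous $\varphi=O(\<v\>^2)$, let $\chi$ be the mild solution on $t\le0$, bounded by a multiple of $\WW$, of
\begin{equation}\label{Adj}
(-\partial_t-\ASf+\kappa)\chi=\LL^*\chi:=\iint F_*(\chi'+\chi'_*-\chi-\chi_*)\,\bSf\,\dd\omega\,\dd v_*\,,\quad\chi(0)=\varphi\,.
\end{equation}

\begin{Thm}\label{T-Corr}
(a) As $\eps\to0$, the variable $\eps(X(\varphi)-\E X(\varphi))$ converges in law, with all its moments, to a centered Gaussian variable of variance
\begin{equation}\label{Cov}
\int F\varphi^2\,\dd z+\int_{-\infty}^0\iiint R(x,v,v_*)\chi(t,x,v)\chi(t,x,v_*)\,\dd v_*\dd v\,\dd x\,\dd t\,.
\end{equation}

\smallskip
\noindent
(b) The second term in \eqref{Cov} equals $\int\varphi(z)\varphi(z_*)\,c(\dd z\,\dd z_*)$ for a finite, symmetric signed measure $c$. For each continuous $\Phi(x,y,v,v_*)$ with compact support in $\{v\ne v_*\}$,
\begin{equation}\label{InvSq}
\begin{aligned}
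\lim_{r\to0^+}\frac1r\int&\Phi\Big(x,\frac{x_*-x}r,v,v_*\Big)\,c(\dd z\,\dd z_*)\\
&=\iiint R(x,v,v_*)\int_0^\infty\Phi(x,s(v_*-v),v,v_*)\,\dd s\,\dd v_*\dd v\,\dd x\,.
\end{aligned}
\end{equation}

\smallskip
\noindent
(c) Let $O\subset\R^3$ be an open set over which $R$ is not a.e.\ zero. Then there are $\varphi_1,\varphi_2\in C_c(O\times\R^3)$, with disjoint supports in the position variable, such that
$$
\lim_{\eps\to0}\eps^2\,\mathrm{Cov}(X(\varphi_1),X(\varphi_2))\ne0\,.
$$
The set $O=\R^3$ has this property unless $S=0$.
\end{Thm}

In (c) the covariance has the same order as the variances, although the two regions are separated by a distance independent of $\eps$. Formula \eqref{InvSq} is an inverse square law. Indeed, in polar coordinates for $v_*-v$, the measure on its right-hand side has the following marginal density in $(x,y,v)$:
$$
\frac1{|y|^2}\int_0^\infty R\Big(x,v,v+q\frac y{|y|}\Big)\,q\,\dd q\,.
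$$

These correlations also occur away from the reservoirs. Let $S=\rho S_0$ with $S_0$ fixed, so that $F=\rho\,\GG_-S_0+O(\rho^2\MM)$. Assume that, from each point of $O$, some past free orbits meet $\{S_0>0\}$ while others miss the support of $S_0$. Then $\GG_-S_0$ is not a local Maxwellian over $O$, and (c) applies for small $\rho$. This covers regions $O$ where $S=\kappa=0$.

Let us compare with earlier work. Out of equilibrium, the covariance was obtained by Spohn \cite{Spohn81}, and the central limit theorem and large deviations by Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}. These results hold on the short time interval of Lanford's theorem \cite{Lanford}. Deng, Hani and Ma \cite{DHM} extended the law of large numbers to every bounded interval on which the Boltzmann equation has a regular solution. The preprint \cite{OAI} states a central limit theorem on such intervals. The long-time result \cite{BGSSeq} concerns equilibrium, where $R=0$. Illner and Pulvirenti \cite{IP} reach all times, for the law of large numbers in a cloud that expands into vacuum. None of these works treats a nonequilibrium steady state. Kinetic limits of such states were obtained for a one-dimensional model at large mean free path \cite{CP} and for the Lorentz gas \cite{BNPP}, at the level of the mean.

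\subsection{Large deviations of the currents}

For admissible $\alpha,\beta$, set
$$
J_T:=\sum_{t_i^-\in[0,T]}\alpha(z_i^-)+\sum_{t_i^+\in[0,T]}\beta(z_i^+)\,,
$$
where the sums run over accepted spheres. For instance, let $\alpha=-\beta$ be a small multiple of $1$ or of $|v|^2$, localized in one reservoir. Then $J_T$ measures the net mass or energy supplied by that reservoir.

\begin{Thm}\label{T-LD}
(a) There are numbers $\Lambda_\eps(\alpha,\beta)$ such that, in the steady state,
$$
\left|\frac{\eps^2}T\log\E\,e^{J_T}-\Lambda_\eps(\alpha,\beta)\right|\le\frac CT\quad\hbox{ for all }T>0\hbox{ and }0<\eps\le1\,.
$$

\smallskip
\noindent
(b) As $\eps\to0$, they converge to
$$
\Lambda(\alpha,\beta):=\int S\,(e^\alpha\eta-1)\,\dd z-\frac12\int\psi\,\QQ(\psi;\eta)\,\dd z\,,
$$
where $(\psi,\eta)$ solves the stationary problem \eqref{Stat}.

\smallskip
\noindent
(c) Let $\alpha,\beta$ be real, and assume that $\ell(\theta):=\Lambda(\theta\alpha,\theta\beta)$ is not affine. Let $0<\theta<1$ and $q=\ell'(\theta)$. Then
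$$
\frac{\eps^2}T\log\P\big(\eps^2J_T\ge qT\big)\to\ell(\theta)-\theta q
$$
as $T\to\infty$ and $\eps\to0$, with no relation imposed between $T$ and $\eps$.
\end{Thm}

Statement (b) is the additivity principle for this gas: the generating function is computed from a single time-independent profile.

\section{Proofs of Lemmas \ref{L-Nu} and \ref{L-Vir}}

\begin{proof}[Proof of Lemma \ref{L-Nu}]
By \eqref{Hyp}, the length of any path outside the unit ball is at most the integral of $\kappa$ along it. Its first and last points in the ball are at distance at most $2$. This gives the first inequality, also for paths with collisions.

The times at which $|x(s)|\ge1$ contribute at most $\int\kappa(\phi_sz)e^{-K(s,z)/2}\,\dd s\le4$ to $\nu$. The height $G\cdot x(s)/|G|$ is a quadratic polynomial with leading coefficient $|G|/2$. Hence the time spent in the ball is at most $4|G|^{-1/2}$. Each coordinate of $x(s)$ is monotone on two complementary half-lines, so the length traveled in the ball is at most $12$. We conclude since $\<v\>\le1+|v|$.
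\end{proof}

\begin{proof}[Proof of Lemma \ref{L-Vir}]
Collisions conserve kinetic energy. The field adds to the left-hand side of \eqref{Energy} the sum of the terms $2G\cdot(x_i(\min(t,t_i^+))-x_i^-)$. By the bound on displacements, this sum is at most $4n+2K$, which proves \eqref{Energy}.

Let $u(x):=x/\<x\>+2G/|G|$. This is the gradient of a convex function, and $|u|\le3$. In a collision, $v_i$ jumps by $q(x_i-x_j)$ with $q\ge0$, and $v_j$ by the opposite amount. Therefore $\sum u(x_i)\cdot v_i$ jumps by
$$
q\,(u(x_i)-u(x_j))\cdot(x_i-x_j)\ge0\,.
$$
Between collisions,
$$
\ASf(u\cdot v)\ge\<x\>^{-3}|v|^2+|G|\ge\tfrac13|G|\<v\>\one_{|x|\le1}\,.
$$
Integrating along all paths and using \eqref{Energy}, we find
$$
\frac{|G|}3\sum_i\int_{I_i}\<v_i\>\one_{|x_i|\le1}\,\dd t\le3\sum_i(|v_i^-|+|v_i^+|)\le3(3n+E+K)\le9\Sigma\,.
$$
The rest of $L$ is at most $K$, and \eqref{Length} follows.
\end{proof}

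\section{The kinetic equations: proof of Theorem \ref{T-Kin}}\label{S-Kin}

We work with Borel functions and the norms $\|\psi\|:=\sup|\psi|/\MM$ and $\|\eta\|:=\sup|\eta|/\WW$. One has $\MM'\MM'_*=\MM\MM_*$ and $\WW'\WW'_*=\WW\WW_*$, while $\iint\MM_*\WW_*\,\bSf\,\dd\omega\,\dd v_*\le C\<v\>$. Hence
\begin{equation}\label{Q<}
|\QQ(\eta;\psi)|\le C\|\eta\|\|\psi\|^2\<v\>\MM\,,\qquad|\QQ(\psi;\eta)|\le C\|\psi\|\|\eta\|^2\<v\>\WW\,.
\end{equation}
The same bounds hold for the gain and loss terms separately, as trilinear maps.

Along a free orbit, $\big||v(s)|^2-|v(0)|^2\big|\le2|x(s)-x(0)|$. By Lemma \ref{L-Nu}, each of the weights $\MM$ and $\WW$ changes by a factor at most $e^{3(2+K(s,z))/8}$. Therefore
\begin{equation}\label{G<}
\GG_-(\<v\>\MM)\le3\nu\MM\,,\qquad\GG_+(\<v\>\WW)\le3\nu\WW\,.
\end{equation}

Give the pairs $(\psi,\eta)$ the norm $\max(\|\psi\|/\rho,\|\eta\|)$. By \eqref{Hyp} and the bounds above, the terms without $\QQ$ in \eqref{Stat} and \eqref{Term} have norm at most a constant $C_0\ge1$. On the ball of radius $C_1:=2C_0$, the other terms have size and Lipschitz constant at most $C\rho$, by \eqref{Q<} and \eqref{G<}. For $\rho_0$ small, the Banach fixed point theorem applies.

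Since $K(s,z)\to\infty$ as $s\to\infty$, the function $\eta=1$ solves the second equation of either problem when $\beta=\varphi=0$. With $\alpha=0$, the first equation is then a contraction that preserves time-independent functions. Its fixed point is $F$. \qed

\smallskip
Two consequences of this proof will be needed. First, if the data are multiplied by $\theta$, the solution is analytic for $|\theta|<1$, being a uniform limit of Picard iterates. Second, the proof applies unchanged if the data are replaced by their moduli and the loss terms are given a plus sign. Thus the fully expanded Picard series converges absolutely.

\section{A cluster expansion on the whole time axis}\label{S-Clu}

\subsection{Clusters and histories}

The algebraic step follows the expansion on trajectories of \cite{BGSSclu}. Two inputs $i,j$ are \textit{in contact} at time $t\in I_i\cap I_j$ if $|x_i(t)-x_j(t)|\le\eps$. This covers both collisions and rejections.

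\begin{Def}
A cluster is a finite set of inputs which, when run alone, is connected by contacts. Two disjoint clusters overlap if, when they are run separately, a member of one comes in contact with a member of the other. A history on a finite set of inputs is a partition of this set into clusters, together with a spanning tree of their overlap graph.
\end{Def}

The paths of a history are those of its clusters, each run alone. Lemma \ref{L-Vir} applies to them and defines $\Sigma(\hh)$ for each history $\hh$. The union of their life intervals is an interval, the \textit{span} of $\hh$. By \eqref{Length}, its length is at most $C\Sigma$.

We use the tree-graph inequality of Penrose \cite{Penrose}.

\smallskip
\noindent
\textbf{Theorem B.} \textit{For a finite connected graph, let $U$ be the sum of $(-1)^{\#\mathrm{edges}}$ over its connected spanning subgraphs. Then $|U|$ is at most the number of its spanning trees.}

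\smallskip
For a history $\hh$, let $\sigma(\hh)\in[-1,1]$ be the number $U$ of its overlap graph, divided by the number of spanning trees. If the overlap graph is a tree with $m$ edges, then $\sigma=(-1)^m$.

Every finite set $\xi$ of inputs has exactly one partition into pairwise nonoverlapping clusters, namely the components of its contact graph. The motion of $\xi$ is the union of their motions. Let $H$ be a sum, over accepted spheres, of a function of the path. Then
$$
e^{H(\xi)}=\sum_{\{B_1,\dots,B_m\}}\prod_ae^{H(B_a)}\prod_{a<b}\big(1-\one_{B_a\text{ overlaps }B_b}\big)\,,
$$
where the sum runs over all partitions of $\xi$ into clusters. Expanding the last product and collecting connected components gives
\begin{equation}\label{Mayer}
e^{H(\xi)}=\sum_{\text{partitions }\pi\text{ of }\xi}\ \prod_{\xi'\in\pi}\ \sum_{\hh\text{ on }\xi'}\sigma(\hh)e^{H(\hh)}\,.
\end{equation}
Taking $H=0$ shows by induction that
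\begin{equation}\label{Cancel}
\sum_{\hh\text{ on }\xi}\sigma(\hh)=\one_{\#\xi=1}\,.
\end{equation}

Define a measure on histories with $n$ inputs by
$$
\int f\,\dd\mm_n:=\frac{\eps^{2-2n}}{n!}\int\sum_{\hh\text{ on }\xi}f(\hh)\,\dd\lambda^{\otimes n}(\xi)\,.
$$
It is invariant under time translations. Let $\dot\mm_n$ be its restriction to the histories whose first birth time lies in $[0,1]$.

\begin{Prop}\label{P-Sum}
For all $0<\eps\le1$,
$$
\sum_{n\ge1}2^n\int e^{\Sigma/8}\,\dd\dot\mm_n\le C\rho\,.
$$
\end{Prop}

The proof occupies the next two subsections.

\subsection{Comparison with a homogeneous gas}

Set $k:=|G|/224$ and $\bar\rho:=3\rho\kappa_1/k$. Let $\bar\mm_n$ be defined in the same way as $\mm_n$, with $S$ and $\kappa$ replaced by
$$
\bar S:=\bar\rho\,e^{-|v|^2/4}\,,\qquad\bar\kappa:=k\<v\>\qquad\hbox{ for all }x\in\R^3\,.
$$
To compare the two measures, describe a history by its partition, its tree, its birth data, its set of rejected inputs and the death times of the others. These determine the paths without reference to $S$ or $\kappa$. By \eqref{Likelihood} in the appendix,
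$$
\frac{\dd\mm_n}{\dd\bar\mm_n}=\prod_i\frac{S(z_i^-)}{\bar S(z_i^-)}\prod_{i\text{ accepted}}\frac{\kappa(z_i^+)}{k\<v_i^+\>}\;e^{-K+kL}\le3^{-n}e^{-E/4-K+kL}\,.
$$
Now $kL\le\Sigma/8$ by \eqref{Length}, and $2e^{1/4}<3$. Therefore
\begin{equation}\label{Compare}
2^ne^{\Sigma/8}\,\dd\mm_n\le\prod_i\one_{|x_i^-|\le1}\,\dd\bar\mm_n\,.
\end{equation}
In other words, dispersion is as effective as absorption throughout the gas, at the price of a constant factor per sphere.

The measure $\bar\mm_n$ is invariant under translations of space-time. Let $\hat\mm_n$ be the corresponding measure per unit volume, obtained by requiring the first birth to occur in $[0,1]^4$. By \eqref{Compare}, it remains to show that the total masses of the $\hat\mm_n$ have sum at most $C\rho$.

\subsection{A quadratic inequality}\label{SS-Quad}

We regard histories as formed by coagulation, as is done for limiting clusters in \cite{PSW,BGSSclu}.

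A history carries $n-1$ \textit{links}. Within each cluster, go through the contacts in chronological order, breaking ties by birth times, and retain those that join two groups not yet connected. For each edge of the spanning tree, retain a first contact between the two clusters. These links form a tree on the $n$ inputs. Let $\tau$ be the time of the last link, or the birth time if $n=1$. No birth takes place after $\tau$.

Let $N(t)$ be the number of spheres alive just after time $t$, and let $p(t)$ be the sum of $\<v_i\>$ over these spheres. Set
$$
Y_n:=\int2^{N(\tau)}\,\dd\hat\mm_n\,,\qquad Z_n:=\int\left(\int_\tau^\infty p(t)2^{N(t)}\,\dd t\right)\dd\hat\mm_n\,.
$$

Fix the birth data, the partition and the tree, and run each block alone. Then $\tau$ is the first time by which all inputs are born, all blocks are connected and all the prescribed overlaps have occurred. It is a stopping time, finite exactly when these data form a history. After $\tau$, deaths occur at the total rate $kp(t)$, and each of them halves $2^N$. Therefore
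\begin{equation}\label{Z<Y}
Z_n\le\frac2kY_n\,.
\end{equation}
Similarly, conditionally on the past of $\tau$, the variable $k\int_\tau^\infty p\,\dd t$ is the sum of $N(\tau)$ independent standard exponential variables, the unused parts of the $\zeta_i$.

Let $n\ge2$, and remove the last link $\{i,j\}$. The inputs split into two sets, of sizes $n_1$ and $n_2$, which carry histories $\hh_1$ and $\hh_2$. This is clear if the link is an overlap. Otherwise it splits a cluster into two groups that have no contact before $\tau$. When run alone, these groups have the same motion as before up to $\tau$, so all the other links persist. In both cases $\tau(\hh_1),\tau(\hh_2)\le\tau$. The history is determined by $\hh_1$, $\hh_2$, the pair $\{i,j\}$, and the choice between the two cases. The normalizations are related by
$$
\frac{\eps^{2-2n}}{n!}\binom n{n_1}=\eps^{-2}\,\frac{\eps^{2-2n_1}}{n_1!}\,\frac{\eps^{2-2n_2}}{n_2!}\,.
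$$
We may thus integrate against $\eps^{-2}\,\dd\hat\mm_{n_1}\dd\hat\mm_{n_2}$ and over the relative translation in $\R^4$ of the two histories. There are two kinds of last links.

\smallskip
\noindent
(i) \textit{The distance between $i$ and $j$ decreases to $\eps$.} Let $s\ge\tau(\hh_1)$ and $s'\ge\tau(\hh_2)$ be the times of this event in $\hh_1$ and $\hh_2$ before translation. Let $\omega$ be the direction of the line of centers. The translation is a function of $(s,s',\omega)$, with Jacobian $\eps^2((v_j(s')-v_i(s))\cdot\omega)_+$. The integral of this Jacobian over $\omega$ is
$$
\pi\eps^2|v_i(s)-v_j(s')|\le\pi\eps^2\<v_i(s)\>\<v_j(s')\>\,.
$$
Moreover $N(\tau)=N_1(s)+N_2(s')$. The factor $2$ for the two cases cancels the factor $\frac12$ for the order of $\hh_1$ and $\hh_2$. Summing over $i$ and $j$ gives a contribution to $Y_n$ of at most $\pi Z_{n_1}Z_{n_2}$.

\smallskip
\noindent
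(ii) \textit{One of the two inputs, say $i$ in $\hh_1$, is born within distance $\eps$ of the other.} Then $i$ is the last born input of $\hh_1$, and its birth time is $\tau(\hh_1)$. For each $s'\ge\tau(\hh_2)$ and each $j$ alive at time $s'$, the spatial translation lies in a ball of radius $\eps$. Moreover $N(\tau)\le N_1(\tau(\hh_1))+N_2(s')$. The contribution is at most $\frac83\pi\eps\,Y_{n_1}Z_{n_2}$.

\smallskip
With \eqref{Z<Y}, we obtain
$$
Y_n\le C_2\sum_{n_1+n_2=n}Y_{n_1}Y_{n_2}\,,\qquad Y_1=2\int\bar S\,\dd v\le C\rho\,,
$$
where $C_2$ depends only on $k$. The partial sums $y_n:=Y_1+\dots+Y_n$ satisfy $y_n\le Y_1+C_2y_{n-1}^2$. If $4C_2Y_1\le1$, induction gives $y_n\le2Y_1$ for all $n$. This proves Proposition \ref{P-Sum}. \qed

\section{The Boltzmann--Grad limit of the expansion}\label{S-Lim}

\subsection{Collision trees}

A \textit{collision tree} $\TSf$ of size $n$ consists of a tree on $\{1,\dots,n\}$, whose edges are again called links, a sign on each link, and for each $i$ a total order on the links containing $i$. A particle with $d$ links is divided by them into $d+1$ \textit{arcs}. Each link has two incoming and two outgoing arcs.

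Let $\eps\ge0$. A \textit{realization} of $\TSf$ assigns a free orbit to each arc, a time and a unit vector $\omega$ to each link, and times $t_i^\pm$ to each particle. Two conditions are imposed. Along each particle, the birth time, the link times and the death time increase. At each link, the incoming states are $(x,v)$ and $(x-\eps\omega,v_*)$ with $(v_*-v)\cdot\omega>0$, and the outgoing arcs start from the same positions. Their velocities are $(v',v'_*)$ if the sign is $+$, and $(v,v_*)$ if it is $-$.

To define a measure on realizations, choose an arc as the root. Distribute its orbit, identified with its state at time $0$, according to $\dd z$. Moving away from the root, each link is reached through one of its four arcs. Distribute its time, the velocity of the partner and its unit vector according to $\bSf\,\dd t\,\dd v_*\dd\omega$. Here both velocities are taken on the side, incoming or outgoing, from which the link is reached, and $\omega$ is reversed on the outgoing side of a $+$ link. This determines the other three orbits. Finally use Lebesgue measure for the times $t_i^\pm$, and restrict to the required order of times. We denote the resulting measure by $\mu_\TSf$.

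This measure does not depend on the root. Indeed, for a single link it is $\bSf\,\dd t\,\dd x\,\dd v\,\dd v_*\dd\omega$, which is invariant under the exchange of the two particles and under $(v,v_*,\omega)\mapsto(v',v'_*,-\omega)$. So the root can be moved across any link.

For $\eps>0$, the $n$ initial orbits determine all orbits and links, and
\begin{equation}\label{Change}
\dd z_1\cdots\dd z_n\prod_i\dd t_i^-\dd t_i^+=\eps^{2n-2}\,\dd\mu_\TSf
\end{equation}
on the set of data that realize $\TSf$. To see this, remove a link that is last for both of its particles; one exists because $\TSf$ has no cycle. Root the two remaining trees at the arcs entering this link. Two free orbits have at most one incoming contact, and on the set of pairs that have one, $\dd z\,\dd z_*=\eps^2\,\dd z\,\bSf\,\dd t\,\dd v_*\dd\omega$. Formula \eqref{Change} follows by induction on $n$.

Since $e^{-\zeta_i}\dd\zeta_i=\kappa(z_i^+)\exp(-\int_{I_i}\kappa)\,\dd t_i^+$, the measure $\eps^{2-2n}\lambda^{\otimes n}$ on the inputs that realize $\TSf$ is $w\,\dd\mu_\TSf$, where
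$$
w:=e^{-K}\prod_iS(z_i^-)\kappa(z_i^+)\,.
$$
Let $\bar w$ be the same weight for the homogeneous gas. When $\eps$ varies with the root orbit and all other parameters fixed, times and velocities do not change. Each path is only translated, by at most $n\eps$ from its position for $\eps=0$. In particular $\bar w$ does not depend on $\eps$.

\subsection{Elimination of recollisions}

A realization is \textit{clean} if unlinked particles are never in contact, and if the contact times of each linked pair form an interval, possibly a point, that begins at the time of the link. A clean realization with $\eps>0$ defines a history. Its clusters are the groups connected by $+$ links, and its overlap graph is the tree given by the $-$ links. Thus $\sigma$ is the product $\sigma(\TSf)$ of the signs. We call such a history \textit{regular}; its collision tree can be read off from its contacts.

\begin{Lem}\label{L-Clean}
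For $\mu_\TSf$-almost all parameters, the realization is clean for $\eps=0$ and for all small $\eps>0$.
\end{Lem}

\begin{proof}
Join the arcs of each particle across its $-$ links, and call the resulting pieces \textit{flights}. Take $\eps=0$ and root the tree in a flight $e_0$. Any other flight $e_m$ is reached through a chain $e_0,e_1,\dots,e_m$ in which consecutive flights share a link. Given $e_{m-1}$ and the time of the last link, the velocity of $e_m$ at that time is one of $v_*,v',v'_*$. Its distribution under $\bSf\,\dd v_*\dd\omega$ gives no mass to any line.

It follows that the relative velocity of $e_m$ and $e_0$, which is constant in time, is a.e.\ nonzero. Their orbits therefore meet at most once. Now let $m\ge2$. By this observation for $e_{m-1}$, the last link a.e.\ takes place away from the position of $e_0$. Then $e_m$ can meet $e_0$ only if their relative velocity lies on a given line. This is a null event.

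Thus flights without a common link stay a positive distance apart on their compact time intervals, and this persists for small $\eps$. For flights with a common link the required property holds because relative motion is rectilinear.
\end{proof}

\begin{Lem}\label{L-Irr}
For each $n$, the $\hat\mm_n$-measure of the set of irregular histories tends to $0$ with $\eps$.
\end{Lem}

\begin{proof}
Root each tree at the first arc of particle $1$, and place its birth in $[0,1]^4$. The integral of $\bar w$ over clean realizations is at most $n!\,Y_n\le Cn!$. By Lemma \ref{L-Clean} and Fatou's lemma, $\bar w$ is integrable over all realizations. By dominated convergence, its integral over those that are not clean tends to $0$.

We argue by induction on $n$. All histories of size $1$ are regular. For $n\ge2$, split an irregular history at its last link as in section \ref{SS-Quad}. Links of kind (ii) contribute $O(\eps)$. For links of kind (i) with $\hh_1$ irregular, the contribution is at most a constant times
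$$
\int_{\text{irregular}}\left(\int_\tau^\infty p\,\dd t\right)\dd\hat\mm_{n_1}\,.
$$
The inner integral has a bounded second moment, by the remark after \eqref{Z<Y}. So this term tends to $0$ by the Cauchy--Schwarz inequality and the induction hypothesis. The same holds if $\hh_2$ is irregular.

In the remaining case, $\hh_1$ and $\hh_2$ are regular and the last link is of kind (i). Join their collision trees by this link, and let all particles move freely after $\tau$. With the same inputs, this gives a realization of a collision tree of size $n$. If it were clean, it would define the original history, which would then be regular. Hence this contribution tends to $0$ by the first paragraph.
\end{proof}

For a function $f$ of finite families of paths that is invariant under time translations, set
$$
[f]_\eps:=\sum_{n\ge1}\int\sigma f\,\dd\dot\mm_n\,,\qquad[f]_0:=\sum_{n\ge1}\frac1{n!}\sum_{\TSf\text{ of size }n}\sigma(\TSf)\int_{\min t_i^-\in[0,1]}fw\,\dd\mu_\TSf\,.
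$$
The realizations in the second formula are taken with $\eps=0$.

\begin{Prop}\label{P-Lim}
Assume that $f=O(e^{\Sigma/8})$, and that $f$ is continuous with respect to spatial translations of the individual paths. Then $[f]_0$ converges absolutely, and $[f]_\eps\to[f]_0$.
\end{Prop}

\begin{proof}
By Proposition \ref{P-Sum}, the term of size $n$ is $O(2^{-n})$, uniformly in $\eps$. Fix $n$. Irregular histories are negligible by \eqref{Compare} and Lemma \ref{L-Irr}. Regular histories give the integral of $\sigma(\TSf)fw$ over clean realizations. By \eqref{Compare}, this integrand is bounded by a multiple of $\one_{|x_1^-|\le1}\bar w$, which is integrable and independent of $\eps$. It converges a.e., by Lemma \ref{L-Clean} and the continuity of $S$, $\kappa$ and $f$. Dominated convergence gives the limit. The same argument with absolute values gives absolute convergence.
\end{proof}

\subsection{Summation of the trees}

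For a history or a realization, let $J:=\sum(\alpha(z_i^-)+\beta(z_i^+))$, summed over accepted spheres. Let $X_t$ be the sum of $\varphi(z_i(t))$ over the spheres alive at time $t$. By \eqref{Energy}, admissible data satisfy
\begin{equation}\label{H<}
|J|\,,\ |J_T|\,,\ |X_t|\le6\delta\Sigma\,,\qquad\hbox{ and }12\delta<\tfrac18\,.
\end{equation}

\begin{Lem}\label{L-Trees}
If $(\psi,\eta)$ solves \eqref{Stat}, then
\begin{equation}\label{Marks}
[ne^J]_0=\int Se^\alpha\eta\,\dd z\,,\qquad[(n-1)e^J]_0=\frac12\int\psi\,\QQ(\psi;\eta)\,\dd z\,.
\end{equation}
If $(\psi_\theta,\eta_\theta)$ solves \eqref{Term} with $\theta\varphi$ in place of $\varphi$, where $|\theta|\le1$, then
\begin{equation}\label{MarkX}
\left[\int_\R X_te^{\theta X_t}\,\dd t\right]_0=\int\varphi\,e^{\theta\varphi}\,\psi_\theta(0,z)\,\dd z\,.
\end{equation}
\end{Lem}

\begin{proof}
Cut an arc at a point $(t,z)$. The tree falls into a backward part, attached to the earlier end of the arc, and a forward part, attached to its later end. With this arc as the root, the measure and the weight $\sigma(\TSf)e^Jw$ both factorize. A tree with a marked arc has no symmetry, because the links of each particle are ordered. So the sum over labels cancels the factor $1/n!$.

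Let $\psi(z)$ and $\eta(z)$ be the signed total weights of all backward and of all forward parts. Follow the cut arc backward, which produces the operator $\GG_-$. The arc may begin with a birth, of weight $Se^\alpha$. Otherwise it begins at a link. The other outgoing arc of this link carries a forward part, of weight $\eta_*$. The incoming arcs carry two backward parts, of weight $\psi'\psi'_*$ or $-\psi\psi_*$ according to the sign. This is the first equation in \eqref{Stat}.

Followed forward, the arc ends either with a death, of weight $\kappa e^\beta$, or at a link, of weight $\psi_*(\eta'\eta'_*-\eta\eta_*)$. This is the second equation. Hence the two sums are the expanded Picard series of section \ref{S-Kin}, which converge absolutely to the solution.

The factor $n$ in \eqref{Marks} amounts to marking a birth. By time invariance, the condition that the first birth lie in $[0,1]$ can be transferred to the marked birth. This gives the first formula. The factor $n-1$ amounts to marking a link. Ordering its two particles gives the second formula, with its factor $\frac12$.

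By time invariance again, the left-hand side of \eqref{MarkX} is the sum over all realizations with an arc marked at time $0$, with the extra weight $\varphi e^{\theta X_0}$. Realizations with a link at a positive time cancel in pairs. Indeed, changing the sign of the latest link changes nothing before that link, and the integrals over later death times are equal to $1$ for both signs. In the remaining realizations, each arc that reaches time $0$ ends with the weight $e^{\theta\varphi}$, after integration over its death time. The recursion above becomes \eqref{Term}, and \eqref{MarkX} follows.
\end{proof}

\section{The steady state: proofs of Theorems \ref{T-Gen}, \ref{T-Corr} and \ref{T-LD}}

\begin{proof}[Proof of Theorem \ref{T-Gen}]
Fix $\eps$. Let $\mathcal N_t$ be the number of finite subsets of the Poisson process of inputs that are clusters whose span contains $t$. A cluster is a history with one block. Hence the formula for factorial moments of a Poisson process and Proposition \ref{P-Sum} give $\E\mathcal N_0<\infty$.

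For $T_0$ large, there is therefore a positive probability that the inputs born outside $[-T_0,T_0]$ contain no cluster whose span contains $0$. Independently, there is a positive probability that no input is born in $[-T_0,T_0]$. Thus $\P(\mathcal N_0=0)>0$. By ergodicity of the Poisson process, there are a.s.\ arbitrarily negative integers $t$ with $\mathcal N_t=0$. A gas started empty at any earlier time is empty at such a time $t$. This constructs the process, which is stationary because the construction commutes with time translations.

From almost every finite configuration the empty state is reached with positive probability, since all spheres are eventually absorbed if none is injected. So every absolutely continuous invariant probability charges the empty state. If there were two of them, the positive and negative parts of their difference would be invariant and mutually singular. Both would charge the empty state, which is impossible. This proves (a).

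Let $H$ be $X_0$ or $J_T$. Keep at first only the inputs born in $[-T_0,T_0]$, whose total intensity is finite. Integrate \eqref{Mayer} against their Poisson law, and use the exponential formula for sums over partitions together with \eqref{Cancel}. We obtain
\begin{equation}\label{LogE}
\E\,e^H=\exp\left(\eps^{-2}\sum_{n\ge1}\int\sigma\,(e^H-1)\,\dd\mm_n\right),
\end{equation}
with all births restricted to $[-T_0,T_0]$. The rearrangement is justified by Proposition \ref{P-Sum} and \eqref{H<}.

The integrand vanishes unless the span meets the time interval of observation. Since the span has length at most $C\Sigma$, the series converges absolutely even without the restriction on births. By \eqref{H<}, the same is true when $\alpha,\beta,\varphi$ are replaced by twice their moduli. Hence $e^H$ is bounded in $L^2$, uniformly in $T_0$. By (a) we may let $T_0\to\infty$, and \eqref{LogE} holds in the steady state with no restriction on births.

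By time invariance it follows that
\begin{equation}\label{DefP}
P_\eps(\theta):=\eps^2\log\E\,e^{\theta X(\varphi)}=\left[\int_\R(e^{\theta X_t}-1)\,\dd t\right]_\eps\,,\qquad|\theta|\le1\,.
\end{equation}
These functions are analytic in the unit disk and bounded uniformly in $\eps$. By Proposition \ref{P-Lim} they converge to the same expression $P_0(\theta)$ with $\eps=0$. Their derivatives at $0$, which are the cumulants multiplied by $\eps^2$, converge as well. Finally $P_0'(\theta)$ is given by \eqref{MarkX}. Integrating from $0$ to $1$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-Corr}]
By homogeneity we may assume that $\varphi$ is admissible. The cumulant of order $m\ge2$ of $\eps X(\varphi)$ is $\eps^{m-2}P_\eps^{(m)}(0)$. It tends to $0$ for $m\ge3$. This gives convergence of moments, and hence convergence in law, to a Gaussian variable. By \eqref{MarkX}, its variance is
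$$
P_0''(0)=\int F\varphi^2\,\dd z+\int\varphi\,\dot\psi(0,z)\,\dd z\,,\qquad\dot\psi:=\partial_\theta\psi_\theta\big|_{\theta=0}\,.
$$
Differentiating \eqref{Term} at $(F,1)$, with $\chi:=\partial_\theta\eta_\theta|_{\theta=0}$, gives
$$
\chi=\chi^0+\GG_+\LL^*\chi\,,\qquad\dot\psi=\GG_-(\LL\dot\psi+g)\,.
$$
Here $\chi^0:=e^{-K(|t|,z)}\varphi(\phi_{|t|}z)$ and $g:=\int R\chi_*\,\dd v_*$. The operator $\LL$ is the linearization of $\BB$ at $F$, whose adjoint is $\LL^*$. The first equation is the mild form of \eqref{Adj}.

Let $(\cdot,\cdot)$ be the integral pairing on $(-\infty,0)\times\R^6$. The operators $\GG_+$ and $\GG_-$ are adjoint for this pairing, and $\int\varphi\,\GG_-f(0,z)\,\dd z=(\chi^0,f)$. Therefore
$$
\int\varphi\,\dot\psi(0,z)\,\dd z=\sum_{m\ge0}\big(\chi^0,(\LL\GG_-)^mg\big)=\sum_{m\ge0}\big((\GG_+\LL^*)^m\chi^0,g\big)=(\chi,g)\,.
$$
All integrals and series converge absolutely, by \eqref{Q<}, \eqref{G<} and the bound $(|\chi^0|,\<v\>\MM)\le3\nu\int|\varphi|\MM\,\dd z$. This proves (a).

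Next, \eqref{DefP} gives $P_0''(0)=[\int X_t^2\,\dd t]_0$. The diagonal terms in $X_t^2$ contribute $\int F\varphi^2\,\dd z$, by marking one arc as in \eqref{MarkX}. The other terms define the measure
$$
\int\Psi\,\dd c:=\Bigg[\sum_{i\ne j}\int_{I_i\cap I_j}\Psi(z_i(t),z_j(t))\,\dd t\Bigg]_0\,,
$$
which is finite because $nL\le C\Sigma^2$.

Take $\Psi=r^{-1}\Phi(x,(x_*-x)/r,v,v_*)$, and split the sum over the at most $9n^2$ ordered pairs of arcs. The relative motion of two arcs is rectilinear, and their relative speed is bounded below on the support of $\Phi$. So each time integral is bounded by a constant depending only on $\Phi$, and we may let $r\to0$ under the sum and the integral.

In a clean realization, two arcs without a common link contribute $0$ in the limit. Two arcs leaving the same link at $x$, with velocities $v$ and $v_*$, contribute
$$
\int_0^\infty\Phi(x,s(v_*-v),v,v_*)\,\dd s\,.
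$$
Two arcs entering the same link contribute the corresponding integral over $s<0$. An incoming and an outgoing arc share only one instant and contribute nothing.

Now root the tree at that link, and sum the four attached parts as in Lemma \ref{L-Trees}, with $(\psi,\eta)=(F,1)$. Outgoing pairs receive the weight $(F'F'_*-FF_*)\bSf$. Incoming pairs receive the weight $FF_*(1-1)\bSf=0$. This is \eqref{InvSq}, and (b) is proved.

Assume that $R$ is not a.e.\ zero over $O$. Take $\Phi=\Phi_0(x,v,v_*)h(|y|)$, where $h\ge0$ is nonzero and supported in $(1,2)$. One can choose $\Phi_0$, supported over a compact subset of $O$, so that the right-hand side of \eqref{InvSq} is not zero. Hence $c$ does not vanish on the open set $\{x,x_*\in O,\ x\ne x_*\}$. By a partition of unity and the density of tensor products, $\int\varphi_1\otimes\varphi_2\,\dd c\ne0$ for some $\varphi_1,\varphi_2$ as in (c). By polarization of (a), this integral is the limit of $\eps^2\,\mathrm{Cov}(X(\varphi_1),X(\varphi_2))$.

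Finally, suppose that $R=0$ a.e. Then $\BB(F,F)=0$, so that $F=\GG_-S$ a.e. By Boltzmann's H theorem (see \cite{BGGL}, section 2.3), a nonnegative function with Gaussian decay and zero collision integral is a Maxwellian or zero. This applies to $F(x,\cdot)$ for a.e.\ $x$.

If $|x|>1$, there is a nonempty open set of velocities whose past orbits avoid the unit ball: take $v$ large, not parallel to $G$, and with $x\cdot v<0$. The function $F(x,\cdot)$ vanishes on this set. Hence $F=0$ a.e.\ in $\{|x|>1\}$. On the other hand, $\GG_-S>0$ on the forward orbits issued from the open set $\{S>0\}$, and these orbits leave the unit ball. Therefore $S=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-LD}]
Apply \eqref{LogE} to $H=J_T$, and consider the time translates of a history whose span has length $D$. One has $J_T=J$ when the span is contained in $[0,T]$, and $J_T=0$ when it is disjoint from $[0,T]$. The first case has measure $(T-D)_+$, and the translates in neither case have measure at most $2D$. By \eqref{H<}, the integral of $e^{J_T}-1$ over all translates is
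$$
T(e^J-1)+O(\Sigma e^{6\delta\Sigma})\,.
$$
Proposition \ref{P-Sum} gives (a), with $\Lambda_\eps:=[e^J-1]_\eps$.

By \eqref{Cancel}, $[1]_\eps=\int S\,\dd z$. By Proposition \ref{P-Lim}, $[e^J]_\eps\to[e^J]_0$. Writing $1=n-(n-1)$ and using \eqref{Marks}, we obtain (b).

For (c), the functions $\theta\mapsto\eps^2T^{-1}\log\E e^{\theta J_T}$ are analytic and uniformly bounded in the unit disk for $T\ge1$. They converge to $\ell$, together with their derivatives. On $(-1,1)$ the function $\ell$ is convex, analytic and not affine, so $\ell'$ is strictly increasing. The upper bound in (c) is the exponential Chebyshev inequality.

For the lower bound, let $\theta<\theta'<1$ and tilt the law by $e^{\theta'J_T}$. Under the tilted law, the mean of $\eps^2J_T/T$ tends to $\ell'(\theta')>q$, and its variance is $O(\eps^2/T)$. Undoing the tilt on a small neighborhood of $\ell'(\theta')$ gives
$$
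\liminf\frac{\eps^2}T\log\P(\eps^2J_T\ge qT)\ge\ell(\theta')-\theta'\ell'(\theta')\,.
$$
Letting $\theta'$ decrease to $\theta$ completes the proof.
\end{proof}

\section{Conclusion and perspectives}

For the gas studied here, the limits $t\to\infty$ and $\eps\to0$ can be taken in the order required by the definition of a steady state, for cumulants of every order. The gas as a whole never stops colliding. Each group of interacting spheres nevertheless disperses, and by Lemma \ref{L-Vir} its total exposure to collisions is at most linear in $\Sigma$. This reduces the convergence of the expansion to a quadratic inequality like the one that gives eternal solutions in \cite{BGGL}.

The results have four limitations. The mass is small, so the hydrodynamic regime, in which the correlations of \cite{DKS} are observed, is out of reach. The large deviation principle is local. The reservoirs absorb at a finite rate, as the comparison \eqref{Compare} requires, and thermal walls are not covered. Finally, $\rho_0$ tends to $0$ with $|G|$, because without a field a slow sphere can stay arbitrarily long in the region where $\kappa=0$. We do not know whether the theorems hold in that case.

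\begin{appendix}

\section{The motion of a finite set of inputs}

Fix distinct birth and death times. Between two of these times the configuration follows the measure-preserving flow of Theorem A. A birth adds a new Lebesgue coordinate, or nothing if it is rejected. A death projects out one coordinate. Under each of these operations the preimage of a null set is a null set. Hence, for almost all birth states, the exceptional sets of Theorem A are never met.

Now let the $\zeta_i$ be independent standard exponential variables. Given the past, each living sphere is absorbed at the finite rate $\kappa(z_i(t))$. By induction on the number of deaths, the joint law of the birth data and of the successive death times is absolutely continuous. So the motion is a.s.\ well defined. Lemma \ref{L-Vir}, applied to the paths stopped at any finite time, bounds their total duration in terms of $n+E+\sum\zeta_i$. Thus every accepted sphere is absorbed in finite time.

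Multiplying the successive conditional densities, we find that, given the birth data, the death times of the accepted spheres have the density
\begin{equation}\label{Likelihood}
\prod_{i\text{ accepted}}\kappa(z_i^+)\exp\left(-\int_{I_i}\kappa(z_i(t))\,\dd t\right).
\end{equation}
This holds on the set of death times compatible with each given set of rejected inputs, and that set does not depend on $S$ or $\kappa$. The same formula holds for the homogeneous gas, where the lifetime of sphere $i$ is at most $\zeta_i/k$.

\end{appendix}

\end{document}
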